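# The sixteen-fold way for finite braided tensor categories

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every slightly degenerate braided finite tensor category, semisimple or not, over an algebraically closed field of characteristic different from 2, has exactly sixteen minimal nondegenerate extensions. We also determine which of them carry an extension of a given ribbon structure. In particular, every super-modular category has a minimal modular extension, with no unitarity hypothesis. The main tool is a Gauss sum with values in the Grothendieck ring, which we show is invertible for every nondegenerate category.

## 1. Introduction

Let $k$ be an algebraically closed field of characteristic $\ne2$. All tensor categories are finite tensor categories over $k$, in the sense of [EGNO].

A braided tensor category $\mathcal B$ is *nondegenerate* if its Müger center $Z_2(\mathcal B)$ is $\mathrm{Vec}$. It is *slightly degenerate* if $Z_2(\mathcal B)\simeq\mathrm{sVec}$; we then write $f$ for the odd line. A *minimal extension* of a slightly degenerate $\mathcal B$ is a nondegenerate $\mathcal C\supset\mathcal B$ in which the centralizer of $\mathcal B$ is $\langle f\rangle$. Extensions are taken up to braided equivalence compatible with the inclusions of $\mathcal B$.

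### Previous results

The existence problem goes back to Müger [M]. Kitaev [K] found the sixteen minimal extensions of $\mathrm{sVec}$. For unitary fusion categories, the "16-fold way" was conjectured in [BGH], and Lan, Kong and Wen [LKW] showed that one extension gives exactly sixteen.

Johnson-Freyd and Reutter [JFR] proved existence for **fusion categories in characteristic zero**. They deduced that **pseudo-unitary** super-modular categories have minimal modular extensions, and left the general super-modular case open [JFR, §1.3].

Without semisimplicity, Gelaki and Sebbag [GS] found sixteen extensions for the pointed categories $\mathrm{sRep}(W\oplus W^*)$. Sebbag [Se] showed that every braided non-semisimple near-group category is an equivariantization of one of these. The general non-semisimple existence question is posed by Décoppet and Stroiński [DS, §1.2], who take a first step towards it.

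### New results

We answer both questions.

**Theorem A.** *Every slightly degenerate braided finite tensor category has exactly sixteen minimal extensions.*

**Theorem B.** *Let $\theta$ be a ribbon twist on a slightly degenerate braided finite tensor category.*

1. *If $\theta_f=-1$, then $\theta$ extends to a ribbon twist on all sixteen minimal extensions.*
2. *If $\theta_f=+1$, then $\theta$ extends to a ribbon twist on exactly four of them.*

*Whenever $\theta$ extends, it does so in exactly two ways. In particular, a minimal modular extension always exists.*

Theorem B is new even for fusion categories over $\mathbb C$. Section 10 applies Theorem A to Sebbag's question on simple extensions.

The proof in [JFR] evaluates an obstruction class using a Klein bottle invariant of a semisimple 2-category, and it needs characteristic zero. Our argument is different. In §3 we attach to each projective object $P$ a scalar $\gamma(P)$, the value of a figure-eight curve labelled by $P$. This needs no pivotal structure. Write $P_L$ for the projective cover of a simple object $L$.

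**Theorem C.** *If $\mathcal Z$ is a nondegenerate braided finite tensor category, then*
$$\mathfrak g=\sum_{L\text{ simple}}\gamma(P_L)\,[L]$$
*is invertible in $\mathrm{Gr}(\mathcal Z)\otimes k$.*

To prove Theorem A, we first embed $\mathcal B$ in a $\mathbb Z/64$-graded braided category whose Müger center is generated by an invertible object $z$ of degree 2. If $z$ were a fermion, the symmetries of $\gamma$ would force a character to vanish on the element $\mathfrak g$ of the Drinfeld center. This contradicts Theorem C. So $z$ is a boson, and condensing it gives a minimal extension.

## 2. Conventions and quoted results

We suppress associators and often write $X$ for $\mathrm{id}_X$. Tensor subcategories are full and closed under subquotients. Duals come with $\mathrm{ev}_X:X^*\otimes X\to\mathbf 1$ and $\mathrm{coev}_X:\mathbf 1\to X\otimes X^*$.

The braiding is $c$, and $s_{X,Y}=c_{Y,X}c_{X,Y}$. A prime on a subcategory denotes its centralizer. Objects of the Müger center are called *transparent*. For invertible $x$, let $q(x)$ be the scalar $c_{x,x}$. Define a tensor automorphism $\mu^x$ of the identity functor by $s_{X,x}=\mu^x_X\otimes x$.

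Put $R_{\mathcal C}=\sum_L\mathrm{FPdim}(L)[P_L]$. Fix a ring homomorphism from the algebraic integers to $k$, and use it to read Frobenius–Perron dimensions in $k$ when needed. Let $\zeta\in k$ be the image of $e^{2\pi\sqrt{-1}/16}$. It is a primitive 16th root of unity. Put $\mathrm i=\zeta^4$.

**(F1) Standard facts** [EGNO, Chapters 6–8].

* Projective objects are injective, and they form a tensor ideal closed under duals.
* $P_L^*$ is the projective cover of the product of $L^*$ with a fixed invertible object. The category is *unimodular* if that object is $\mathbf 1$.
* A surjective tensor functor $G:\mathcal C\to\mathcal D$ preserves projectives and satisfies $G(R_{\mathcal C})=\frac{\mathrm{FPdim}\,\mathcal C}{\mathrm{FPdim}\,\mathcal D}R_{\mathcal D}$. Every object of $\mathcal D$ is a quotient of some $G(X)$.
* A fully faithful tensor functor between categories of equal FPdim is an equivalence.
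* The components of a faithful grading have equal FPdim. Morita equivalence preserves FPdim.
* The Drinfeld center $Z(\mathcal C)$ is nondegenerate, of dimension $\mathrm{FPdim}(\mathcal C)^2$.

**(F2) Nondegeneracy** [Sh]. For a tensor subcategory $\mathcal D$ of a braided $\mathcal C$,
$$\mathrm{FPdim}(\mathcal D)\,\mathrm{FPdim}(\mathcal D')=\mathrm{FPdim}(\mathcal C)\,\mathrm{FPdim}(\mathcal D\cap Z_2(\mathcal C)).$$
If $\mathcal C$ is nondegenerate, then $\mathcal D''=\mathcal D$ and the Hopf pairing on the coend of $\mathcal C$ is nondegenerate. In that case $\mathcal C$ is factorizable, hence unimodular [EGNO, §8.10].

**(F3) Simple algebras** [CSZ]. The category of modules over a simple algebra in a finite tensor category is an exact module category.

**(F4) Condensation** [EGNO, §8.23]. Let $w\in\mathcal E$ be transparent and invertible, with $q(w)=1$ and order $n$ a power of 2. Modules over the algebra $\bigoplus_{j\bmod n}w^j$ form a braided tensor category $\mathcal E_w$ of dimension $\mathrm{FPdim}(\mathcal E)/n$. The free module functor is a surjective braided tensor functor.

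**(F5) Extension theory** [DN1; DN2, §§2, 4, 5, 8]. A *braided $\mathcal B$-module category* is a module category with natural automorphisms $\sigma_{X,m}$ of $X\triangleright m$ satisfying the identities of a double braiding:
$$\sigma_{X,Y\triangleright m}=c_{Y,X}\,(Y\triangleright\sigma_{X,m})\,c_{X,Y},\tag{1}$$
$$\sigma_{X\otimes Y,m}=(X\triangleright\sigma_{Y,m})\,c_{Y,X}\,(Y\triangleright\sigma_{X,m})\,c_{Y,X}^{-1}.\tag{2}$$
These form a braided monoidal 2-category. An exact braided module category $\mathcal M$ is invertible if and only if the functor
$$\alpha:\mathcal B\to\mathrm{End}_{\mathcal B}(\mathcal M),\qquad X\mapsto X\triangleright-,$$
is an equivalence. Here $\alpha(X)$ has module structure $c_{X,Y}$.

The invertible ones form a braided 2-categorical group. Its homotopy groups are $\pi_0=\mathrm{Pic}_{br}(\mathcal B)$, the group $\pi_1$ of transparent invertible objects, and $\pi_2=k^\times$. The Whitehead pairing $\pi_0\times\pi_1\to k^\times$ is bimultiplicative and is given by the scalar $\sigma_{x,-}$. Self-braiding defines a quadratic function $Q:\pi_0\to\pi_1$.

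For a finite abelian group $\Lambda$, braided $\Lambda$-graded extensions of $\mathcal B$ correspond to braided monoidal 2-functors from $\Lambda$ to this 2-categorical group. These are constructed in two steps.

* A homomorphism $\Lambda\to\pi_0$ lifts to a braided functor into the 1-truncation if and only if $Q$ is trivial on its image. The lifts form a torsor over $\mathrm{Ext}(\Lambda,\pi_1)$.
* A lift extends to a braided 2-functor if and only if a natural obstruction in $H^4_{br}(\Lambda,k^\times)$ vanishes. The extensions then form a torsor over a quotient of the group of quadratic forms $\Lambda\to k^\times$.

Finally, there is a natural exact sequence, due to Eilenberg and Mac Lane [DN2, §2.1]:
$$0\to\mathrm{Hom}(\Lambda[2],k^\times)\to H^4_{br}(\Lambda,k^\times)\to\mathrm{Ext}(\Lambda,\mathrm{Hom}(\Lambda,k^\times)).\tag{3}$$

We also need one consequence of (F2). A braided $\mathcal C$ embeds in $Z(\mathcal C)$. So does its reverse, with image $\mathcal C^-$. Let $Z(\mathcal C)_+$ be the centralizer of $Z_2(\mathcal C)$ in $Z(\mathcal C)$.

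**Lemma 1.** *The tensor product $\mathcal C\boxtimes\mathcal C^-\to Z(\mathcal C)_+$ is surjective, and $\mathrm{FPdim}\,Z(\mathcal C)_+=\mathrm{FPdim}(\mathcal C)^2/\mathrm{FPdim}\,Z_2(\mathcal C)$.*

*Proof.* By the definition of the braiding of $Z(\mathcal C)$, the subcategories $\mathcal C$ and $\mathcal C^-$ are each other's centralizers. So the subcategory they generate has centralizer $\mathcal C\cap\mathcal C^-=Z_2(\mathcal C)$. Apply (F2). ∎

## 3. The figure-eight trace

A *pairing* on a tensor category is a family of bilinear forms
$$\langle\ ,\ \rangle:\mathrm{Hom}(P,\mathbf 1)\times\mathrm{Hom}(\mathbf 1,P)\to k\qquad(P\text{ projective})$$
such that $\langle\varphi g,\psi\rangle=\langle\varphi,g\psi\rangle$ for every morphism $g$ between projectives. We allow degenerate pairings.

**Lemma 2.** *A unimodular tensor category has a pairing that is nondegenerate for every $P$.*

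*Proof.* Fix nonzero maps $a:P_{\mathbf 1}\to\mathbf 1$ and $b:\mathbf 1\to P_{\mathbf 1}$. Write $\varphi=a\tilde\varphi$ and define $\langle\varphi,\psi\rangle$ by $\tilde\varphi\psi=\langle\varphi,\psi\rangle b$.

Suppose $\tilde\varphi\psi\ne0$. By injectivity of $P$, write $\psi=\tilde\psi b$. Then $\tilde\varphi\tilde\psi$ is nonzero on the socle of $P_{\mathbf 1}$, hence invertible, and so $a\tilde\varphi\ne0$. Thus every lift of $\varphi=0$ gives the value 0, and the form is well defined. It is then clearly a pairing.

If $\varphi\ne0$, then $\tilde\varphi$ is a split epimorphism, so $\tilde\varphi\psi=b$ for some $\psi$. If $\psi\ne0$, then $b$ factors through $\psi$ by injectivity of $P_{\mathbf 1}$. This proves nondegeneracy. ∎

In a braided tensor category with a pairing, put
$$e_X=\mathrm{ev}_X\,c_{X,X^*}:X\otimes X^*\to\mathbf 1,\qquad \rho_{X,Y}=(X\otimes e_Y)(s_{X,Y}^{-1}\otimes Y^*).$$
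For $P$ projective and $g\in\mathrm{End}(P)$, define
$$\gamma(P,g)=\langle e_P,(g\otimes P^*)\mathrm{coev}_P\rangle,\qquad\gamma(P)=\gamma(P,\mathrm{id}).$$
This does not depend on the choice of dual. We extend $\gamma$ linearly to formal combinations of projectives. In Theorem C the pairing is any nondegenerate one.

In a modular category, $\gamma(P)$ is the modified trace of $\theta_P^{-1}$, up to normalization; see [GR, SW] for such traces. In the fusion case, $\gamma(R_{\mathcal C})$ is a Gauss–Frobenius–Perron sum in the sense of [DGNO, §6].

**Lemma 3.** *For any pairing, the following hold.*

(a) *$\gamma(P,gh)=\gamma(P',hg)$ for $h:P\to P'$ and $g:P'\to P$. If the pairing is nondegenerate, so is the form $(g,h)\mapsto\gamma(P,gh)$ on $\mathrm{End}(P)$.*

(b) *$\gamma(P^*)=\gamma(P)$.*

(c) *For any object $Y$ and any $h\in\mathrm{End}(P\otimes Y)$,*
$$\gamma(P\otimes Y,h)=\gamma\big(P,\ \rho_{P,Y}(h\otimes Y^*)(P\otimes\mathrm{coev}_Y)\big).$$

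(d) *If $x$ is invertible and $\mu_P^x$ is a scalar $\lambda$, then $\gamma(P\otimes x)=q(x)^{-1}\lambda^{-1}\gamma(P)$.*

*Proof.* (a) We have
$$\gamma(P,gh)=\langle e_P(g\otimes P^*),\ (h\otimes P^*)\mathrm{coev}_P\rangle.$$
Cyclicity follows from dinaturality of $e$ and $\mathrm{coev}$. For $P'=P$, the two arguments range bijectively over $\mathrm{Hom}(P\otimes P^*,\mathbf 1)$ and $\mathrm{Hom}(\mathbf 1,P\otimes P^*)$. This gives nondegeneracy.

(b) The braiding identifies the tensor product with its opposite. Hence $X$ is a left dual of $X^*$, with evaluation $e_X$ and coevaluation $c_{X^*,X}^{-1}\mathrm{coev}_X$. Using this dual,
$$\gamma(P^*)=\langle e_Pc_{P^*,P},\ c_{P^*,P}^{-1}\mathrm{coev}_P\rangle=\gamma(P).$$

(c) The map $e_X$ is the mate of the Drinfeld morphism $u_X:X\to X^{**}$. The identity $u_{X\otimes Y}=(u_X\otimes u_Y)s_{X,Y}^{-1}$ [EGNO, §8.9] reads $e_{X\otimes Y}=e_X(\rho_{X,Y}\otimes X^*)$. Now move $\rho_{P,Y}\otimes P^*$ across the pairing.

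(d) Apply (c) and $e_x\mathrm{coev}_x=q(x)^{-1}$. ∎

## 4. Proof of Theorem C

Identify the abelian category $\mathcal Z$ with $A$-mod for a basic algebra $A$. Let $p_i$ be a complete set of primitive orthogonal idempotents, with corresponding simple modules $L_i$.

By Lemma 3(a), $\gamma$ gives a nondegenerate symmetric form on $A$. Thus $A\cong A^\vee$ as bimodules, where $\vee$ denotes the linear dual. Also, every symmetric linear form on $A$ is obtained from $\gamma$ by multiplication with an element of the center of $A$, which is $\mathrm{End}(\mathrm{id}_{\mathcal Z})$. Applying this to the character of the module $\mathbf 1$, we obtain $\upsilon\in\mathrm{End}(\mathrm{id}_{\mathcal Z})$ with
$$\gamma(P,\upsilon_P)=\dim\mathrm{Hom}(P,\mathbf 1)\qquad\text{for all projective }P.\tag{4}$$
We will find $x\in\mathrm{Gr}(\mathcal Z)\otimes k$ such that the left side equals $\gamma([P]x)$ for all $P$.

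**Step 1: expressing $\upsilon$ through the coend.** The Deligne product $\mathcal Z\boxtimes\mathcal Z^{op}$ is the category of $A$-bimodules, with $X\boxtimes Y=\mathrm{Hom}_k(Y,X)$. So there is an exact functor $T$ from bimodules to $\mathcal Z$ with
$$T(\mathrm{Hom}_k(Y,X))=X\otimes Y^*.$$

The action maps $\pi_Y:A\to\mathrm{End}_k(Y)$ exhibit $A$ as the end of the bimodules $\mathrm{End}_k(Y)$. The maps $\iota_Y:\mathrm{End}_k(Y)\to A^\vee$, $v\mapsto\mathrm{tr}(v\,\cdot)$, exhibit $A^\vee$ as their coend. These are a finite limit and a finite colimit, so $T$ preserves them:
$$T(A)=\int_YY\otimes Y^*,\qquad F:=T(A^\vee)=\int^YY\otimes Y^*.$$

In particular, $\mathrm{Hom}(\mathbf 1,T(A))=\mathrm{End}(\mathrm{id}_{\mathcal Z})$. Let $\eta:\mathbf 1\to T(A)$ correspond to the identity. A central element $a\in A$ then corresponds to $T(a)\eta$. Since $A\cong A^\vee$, every morphism $\mathbf 1\to F$ has the form $T(t)\eta$ for a bimodule map $t:A\to A^\vee$.

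The maps $\rho_{X,Y}$ are dinatural in $Y$ and induce $\rho_X:X\otimes F\to X$. Consider
$$\mathrm{Hom}(\mathbf 1,F)\to\mathrm{End}(\mathrm{id}_{\mathcal Z}),\qquad\xi\mapsto\big(\rho_X(X\otimes\xi)\big)_X.$$
Regard $Y$ as the left dual of $Y^*$ through $e_Y$. Then this is the map induced by the Hopf pairing for the reversed braiding, so it is bijective by (F2). Hence there is a bimodule map $t:A\to A^\vee$ with
$$\upsilon_X=\rho_X\big(X\otimes T(t)\eta\big)\qquad\text{for all }X.\tag{5}$$

**Step 2: the functor $P\otimes-$.** Fix a projective $P$. The exact functor $U=P\otimes-$ has the form $M\otimes_A-$ for a bimodule $M$ that is projective on the right. For a simple left module $L$, a simple right module $S$, and $n>0$,
$$\mathrm{Tor}_n^{A\otimes A^{op}}(M,L\otimes_kS)=\mathrm{Tor}_n^A(S,UL)=0,$$
because $UL$ is projective. So $M$ is a projective bimodule. Decomposing $M$ and evaluating at the simple objects gives a natural isomorphism
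$$U(Y)\cong\bigoplus_iU_i\otimes_kp_iY,\qquad U_i=P\otimes L_i.$$

**Step 3: computing the trace.** The functor $H(V)=\mathrm{Hom}(P,P\otimes T(V))$ on bimodules is exact, and $H(\mathrm{Hom}_k(Y,X))=\mathrm{Hom}(UY,UX)$. Step 2 and the universal property of the Deligne product give, naturally in $V$,
$$H(V)\cong\bigoplus_{i,j}\mathrm{Hom}(U_j,U_i)\otimes_kp_iVp_j.$$
We identify two things under this isomorphism.

* The element $P\otimes\eta\in H(A)$ is $\sum_i\mathrm{id}_{U_i}\otimes p_i$. Indeed, $H(\pi_Y)$ sends both to $\mathrm{id}_{UY}$, and $\pi_Y$ is injective for $Y=A$.
* The functional $h\mapsto\gamma(P,\rho_Ph)$ on $H(A^\vee)$ is
$$\sum_{i,j} g_{ij}\otimes v_{ij}\longmapsto\sum_i\gamma(U_i,g_{ii})\,v_{ii}(1).$$
Indeed, both functionals pull back along $H(\iota_Y)$ to $\gamma(UY,-)$, by Lemma 3(c) and 3(a) respectively, and $\iota_Y$ is surjective for $Y=A$.

Together with (4) and (5), this gives
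$$\dim\mathrm{Hom}(P,\mathbf 1)=\sum_ix_i\,\gamma(P\otimes L_i),\qquad x_i=t(p_i)(1).$$
The scalars $x_i$ do not depend on $P$.

The multiplicity of $P_L$ in $P\otimes L_i$ is $\dim\mathrm{Hom}(P,L\otimes L_i^*)$. So the functional $\dim\mathrm{Hom}(P,-)$ takes the same value on $[\mathbf 1]$ and on $\mathfrak g\cdot\sum_ix_i[L_i^*]$. This holds for every $P$, and therefore
$$\mathfrak g\cdot\sum_ix_i[L_i^*]=[\mathbf 1].\qquad∎$$

## 5. Ramond module categories

From now on, $\mathcal B$ is slightly degenerate.

Let $\mathcal M$ be an exact indecomposable braided $\mathcal B$-module category. By (1), $\sigma_{f,-}$ is an endomorphism of the invertible module functor $\alpha(f)$, so it is a scalar. By (2), this scalar is $\pm1$. We call it the *sign* of $\mathcal M$, and we call $\mathcal M$ *Ramond* if its sign is $-1$. The idea of finding such categories inside $Z(\mathcal B)$ comes from [JFR].

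**Proposition 4.**

(a) *Every exact indecomposable braided $\mathcal B$-module category is invertible.*

(b) *A Ramond module category exists.*

(c) *There are at most two elements of $\mathrm{Pic}_{br}(\mathcal B)$ of each sign.*

*Proof.* (a) A morphism $\varphi:\alpha(X)\to\mathrm{Id}$ is a natural family $\varphi_m:X\triangleright m\to m$ with $\varphi_{Y\triangleright m}=(Y\triangleright\varphi_m)c_{X,Y}$. By naturality of $\sigma$, then (1), then naturality of $\varphi$,
$$\begin{aligned}\sigma_{Y,m}(Y\triangleright\varphi_m)&=(Y\triangleright\varphi_m)\,\sigma_{Y,X\triangleright m}\\&=\varphi_{Y\triangleright m}(X\triangleright\sigma_{Y,m})\,c_{Y,X}\\&=\sigma_{Y,m}\,\varphi_{Y\triangleright m}\,c_{Y,X}.\end{aligned}$$
Therefore
$$(Y\triangleright\varphi_m)\circ\big((s_{Y,X}-\mathrm{id})\triangleright m\big)=0.\tag{6}$$

Let $I\in\mathcal B$ represent the functor $X\mapsto\mathrm{Hom}(\alpha(X),\mathrm{Id})$, and let $\varphi:\alpha(I)\to\mathrm{Id}$ be the universal morphism. Let $g:Y^*\otimes Y\otimes I\to I$ be the mate of $s_{Y,I}-\mathrm{id}$. By (6), $\varphi\circ\alpha(g)=0$, so $g=0$. Thus $I$ is transparent, and hence a sum of copies of $\mathbf 1$ and $f$.

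We have $\mathrm{Hom}(\mathbf 1,I)=k$. A nonzero $\varphi:\alpha(f)\to\mathrm{Id}$ would be invertible. Naturality would then give $\varphi_{f\triangleright m}=f\triangleright\varphi_m$. The module condition gives $\varphi_{f\triangleright m}=-f\triangleright\varphi_m$, a contradiction. Hence $I=\mathbf 1$.

By rigidity, $\dim\mathrm{Hom}(\alpha X,\alpha Y)=\dim\mathrm{Hom}(X,Y)$ for all $X,Y$. So the faithful functor $\alpha$ is full. By (F1) it is an equivalence.

(b) Consider the direct summand of $Z(\mathcal B)$ on which $\mu^f=-1$. It is nonzero because $Z(\mathcal B)$ is nondegenerate. The double braiding makes it a braided $\mathcal B$-module category.

Like any finite module category, it is the category of modules over some algebra in $\mathcal B$. The modules over a simple quotient of this algebra form a full module subcategory, which inherits $\sigma$. This subcategory is indecomposable, and it is exact by (F3).

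(c) The sign is a homomorphism, so it suffices to consider an invertible $\mathcal N$ of sign $+1$. We first find a simple $n\in\mathcal N$ with $\sigma_{-,n}=\mathrm{id}$.

Fix $0\ne m\in\mathcal N$, and let $G=\underline{\mathrm{Hom}}(m,-):\mathcal N\to\mathcal B$. This is a module functor, so $G(\sigma_{Y,n})$ is an automorphism of $Y\otimes G(n)$. By (2), the maps
$$G(\sigma_{Y,n})\,c_{Y,G(n)}^{-1}:G(n)\otimes Y\to Y\otimes G(n)$$
form a half-braiding. Thus $G$ lifts to $Z(\mathcal B)$, where $s_{Y,G(n)}=G(\sigma_{Y,n})$ for $Y\in\mathcal B$. By (1), the lift is still a module functor. Since the sign is $+1$, it takes values in $Z(\mathcal B)_+$.

By Lemma 1, there is a nonzero map $X\otimes V\to G(m)$ in $Z(\mathcal B)$ with $X\in\mathcal B$ and $V\in\mathcal B^-$. By duality we obtain a nonzero map $V\to G(n')$ in $Z(\mathcal B)$, for some $n'\in\mathcal N$. Since $V$ centralizes $\mathcal B$, the adjoint map $j:V\triangleright m\to n'$ satisfies
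$$\sigma_{Y,n'}(Y\triangleright j)=Y\triangleright j\qquad\text{for all }Y.$$
Any simple subobject $n$ of the image of $j$ therefore has $\sigma_{-,n}=\mathrm{id}$.

Now (1) gives $\sigma_{Y,X\triangleright n}=s_{Y,X}\triangleright n$. This determines $\sigma$, because every object of $\mathcal N$ is a quotient of some $X\triangleright n$.

Let $D=\underline{\mathrm{Hom}}(n,n)$, with evaluation $\epsilon:D\triangleright n\to n$. Naturality of $\sigma$ gives
$$(Y\triangleright\epsilon)(s_{Y,D}\triangleright n)=Y\triangleright\epsilon.$$
By adjunction, $s_{Y,D}=\mathrm{id}$. So $D$ is an algebra in $\mathrm{sVec}$. As $n$ is simple, $D$ is a division superalgebra, that is, $k$ or the Clifford algebra $\mathrm{Cl}_1$. The pair $(\mathcal N,n)$ is determined by $D$, so there are at most two possibilities. ∎

## 6. A cyclic extension

Fix a Ramond module category $\mathcal M$. By Proposition 4, the group $\mathrm{Pic}_{br}(\mathcal B)$ has order 2 or 4. So the order of $\mathcal M$ divides 4.

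**Lemma 5.** $Q(\mathcal M)=\mathbf 1$.

This is the Whitehead product identity $[\iota,\eta]=0$ in $\pi_4(S^2)$. The semisimple case appears in [JFR].

*Proof.* Let $x=Q(\mathcal M)$. The self-braiding $b$ of $\mathcal M\boxtimes_{\mathcal B}\mathcal M$ is isomorphic to the action of $x$. On the triple product, put $b_1=b\boxtimes1$ and $b_2=1\boxtimes b$. Pseudonaturality of the braiding in its two variables, applied to $b$, gives 2-cells
$$S:b_1b_2b_1\Rightarrow b_2b_1b_2,\qquad S':b_2b_1b_2\Rightarrow b_1b_2b_1.$$
The Yang–Baxter coherence axiom of a braided monoidal 2-category says that $S'S=\mathrm{id}$.

Replace $b_1$ by $x_1$, the action of $x$ to the left of the first factor. Replace $b_2$ by $x_2$, the action of $x$ between the first two factors. Let $u:x_1\Rightarrow x_2$ and $v:x_2\Rightarrow x_1$ be the two pseudonaturality cells that move $x$ past $\mathcal M$. The scalar $vu$ is the Whitehead pairing of $\mathcal M$ and $x$.

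The cell $S$ moves the last factor of $x_1x_2x_1$ to the front by two interchangers and applies $u$ to it. The cell $S'$ does the same to $x_2x_1x_2$, using $v$. Identify $x_2$ with $x_1$ through $u$. Each interchanger becomes $q(x)=\pm1$, so $S=1$ and $S'=vu$.

Hence $\sigma_{x,-}=1$. Since $\mathcal M$ is Ramond, $x\ne f$. ∎

**Proposition 6.** *There is a braided $\mathbb Z/64$-graded extension $\mathcal C=\bigoplus_j\mathcal C_j$ of $\mathcal B$ such that $\mu^f=(-1)^j$ on $\mathcal C_j$, and $Z_2(\mathcal C)$ is the pointed fusion category generated by an object $z\in\mathcal C_2$ of order 32.*

*Proof.* By Lemma 5 and (F5), the homomorphism $\mathbb Z/4\to\mathrm{Pic}_{br}(\mathcal B)$ sending $1$ to $\mathcal M$ lifts to the 1-truncation. Consider the obstruction of a lift, in the sequence (3).

Pullback along $\mathbb Z/16\to\mathbb Z/4$ kills the Ext term: it is induced by multiplication by 4, and the coefficients have exponent 4. A further pullback along $\mathbb Z/32\to\mathbb Z/16$ kills the Hom term, because this surjection vanishes on 2-torsion. So there is a braided $\mathbb Z/32$-graded extension $\mathcal D$ with $\mathcal D_1=\mathcal M$. On $\mathcal D_j$ we have $\mu^f=(-1)^j$.

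Let $\mathcal E$ be the centralizer of $\mathcal B$ in $\mathcal D$. Since $f$ is not transparent in $\mathcal D$, (F2) gives $\mathrm{FPdim}\,\mathcal E=32$. The category $\mathcal E$ is graded and lies in even degrees, with $\mathcal E_0=\langle f\rangle$. So all sixteen even components of $\mathcal E$ are nonzero. Also, $\mathcal E$ is semisimple, because its unit object is projective.

Take a simple $x\in\mathcal E_2$. Lemmas 2 and 3, applied in $\mathcal E$, give $\gamma(x)\ne0$ and $\gamma(x\otimes f)=-\gamma(x)$. Hence $x\otimes f\not\cong x$. As $x\otimes x^*$ lies in $\langle f\rangle$, it follows that $x$ is invertible.

The tensor automorphism $\mu^x$ is trivial on $\mathcal D_0$. So it equals $\lambda^j$ on $\mathcal D_j$, for some $\lambda$ with $\lambda^{32}=1$. Choose $\kappa$ with $\kappa^4=\lambda^{-1}$. Then $\kappa^{128}=1$, so $j\mapsto\kappa^{j^2}$ is a quadratic form on $\mathbb Z/64$. Let $\mathcal P$ be the corresponding pointed braided fusion category, with simple objects $\delta_j$. Put
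$$\mathcal C=\bigoplus_{j\in\mathbb Z/64}\mathcal D_{j\bmod32}\boxtimes\delta_j\ \subset\ \mathcal D\boxtimes\mathcal P,\qquad z=x\boxtimes\delta_2.$$
On $\mathcal C_j$ we have $\mu^z=\lambda^j\kappa^{4j}=1$, so $z$ is transparent.

Finally, $Z_2(\mathcal C)$ lies in even degrees and meets $\mathcal B$ in $\mathrm{Vec}$. Tensoring with powers of $z$ shows that it consists of sums of such powers, and that $z^{32}\cong\mathbf 1$. ∎

## 7. Existence

We first record a criterion.

> **(∗)** The minimal extensions of $\mathcal B$ are exactly its braided $\mathbb Z/2$-graded extensions with $\mu^f=-1$ on the odd part.

In a minimal extension, $\mathcal B=\mathcal B''=\langle f\rangle'$, so $\mu^f$ defines such a grading. Conversely, given such a grading, the centralizer of $\mathcal B$ is even, so it equals $\langle f\rangle$. Since $f$ is not transparent, the Müger center is trivial.

Let $\mathcal C$ and $z$ be as in Proposition 6. As $z$ is transparent, $q(z)=\pm1$.

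**Proposition 7.** $q(z)=1$.

*Proof.* Suppose $q(z)=-1$. Let $R_j$ be the degree $j$ part of $R_{\mathcal C}$.

**Step 1.** *For every pairing on $\mathcal C$ and every $j$, we have $\gamma(R_j)=0$.*

By (F1),
$$R_j[f]=R_j,\qquad R_j[z]=R_{j+2},\qquad R_j^*=R_{-j}.$$
For even $j$, Lemma 3(d) with $x=f$ gives $\gamma(R_j)=-\gamma(R_j)$, so $\gamma(R_j)=0$.

With $x=z$ it gives $\gamma(R_{j+2})=-\gamma(R_j)$ for all $j$. In particular, $\gamma(R_1)=-\gamma(R_{-1})$. But $\gamma(R_1)=\gamma(R_{-1})$ by Lemma 3(b). So the odd terms vanish too.

**Step 2.** *A character of the Drinfeld center.*

Let $\mathcal Z=Z(\mathcal C)$, with a nondegenerate pairing and trace $\gamma_{\mathcal Z}$. It is $\mathbb Z/64$-graded by the degree of the underlying object. Hence the formula
$$\chi(W)=\mathrm i^{\deg W}\,\mathrm{FPdim}(W)\qquad(W\text{ simple})$$
defines a ring homomorphism $\mathrm{Gr}(\mathcal Z)\to k$, with $\chi(z)=-1$.

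Since $(\mu^z)^{32}=1$, the category $\mathcal Z$ is the direct sum of the subcategories $\mathcal Z^\lambda$ on which $\mu^z=\lambda$. Here $\mathcal Z^1=Z(\mathcal C)_+$. Write
$$\chi(\mathfrak g)=\sum_\lambda\tau_\lambda,\qquad\tau_\lambda=\sum_{W\in\mathcal Z^\lambda\text{ simple}}\chi(W)\,\gamma_{\mathcal Z}(P_W).$$
Tensoring with $z$ permutes the simple objects of $\mathcal Z^\lambda$. It multiplies $\chi(W)$ by $-1$, and it multiplies $\gamma_{\mathcal Z}(P_W)$ by $-\lambda^{-1}$. Thus $\tau_\lambda=\lambda^{-1}\tau_\lambda$, and $\tau_\lambda=0$ for $\lambda\ne1$.

**Step 3.** *The term $\tau_1$ vanishes.*

By Lemma 1 and (F1), $R_{\mathcal C}R_{\mathcal C^-}=32\,R_{\mathcal Z^1}$. Taking homogeneous components gives
$$32\,\tau_1=\sum_{j,l}\mathrm i^{j+l}\,\gamma_{\mathcal Z}(R_jR_l^-),\tag{7}$$
where $R_l^-$ is the degree $l$ part of $R_{\mathcal C^-}$.

Fix a projective object $P'$ of $\mathcal C^-$. For $P$ projective in $\mathcal C$, the product $P\otimes P'$ is projective in $\mathcal Z^1$, hence in $\mathcal Z$. So
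$$\langle\varphi,\psi\rangle'=\langle\varphi\otimes e_{P'},\ \psi\otimes\mathrm{coev}_{P'}\rangle$$
defines a pairing on $\mathcal C$. Let $\gamma'$ be its trace.

Since $s_{P,P'}=\mathrm{id}$, we have $e_{P\otimes P'}=e_P(P\otimes e_{P'}\otimes P^*)$. Braiding $P'\otimes P'^*$ past $P^*$ then shows that $\gamma_{\mathcal Z}(P\otimes P')=\gamma'(P)$. By Step 1, $\gamma_{\mathcal Z}(R_j[P'])=0$ for all $j$. Thus (7) gives $\tau_1=0$.

We have shown that $\chi(\mathfrak g)=0$. This contradicts Theorem C. ∎

We can therefore condense $z$. The category $\mathcal C_z$ is $\mathbb Z/2$-graded. The algebra $\bigoplus_jz^j$ has exactly one invertible summand in each even degree, so the free module functor identifies the two components of $\mathcal C_z$ with $\mathcal C_0=\mathcal B$ and $\mathcal C_1$. This functor is braided, so $\mu^f=-1$ on the odd component.

By (∗), **$\mathcal C_z$ is a minimal extension of $\mathcal B$.**

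## 8. There are exactly sixteen

**Upper bound.** Apply (∗) and (F5) with $\Lambda=\mathbb Z/2$. There are at most two Ramond module categories. Each has at most $|\mathrm{Ext}(\mathbb Z/2,\mathbb Z/2)|=2$ lifts to the 1-truncation. Each lift has at most four extensions, since there are four quadratic forms on $\mathbb Z/2$. So there are at most sixteen minimal extensions, and at most eight with a given odd part.

**An invariant.** The category $\mathcal B$ is the even part of a nondegenerate category, so it is unimodular. Fix a nondegenerate pairing on $\mathcal B$. It extends uniquely to every minimal extension $\mathcal C$, since odd objects have no nonzero maps to or from $\mathbf 1$. Put
$$\Gamma(\mathcal C)=\gamma(R_{\mathcal C})=\mathrm{FPdim}(\mathfrak g)\in k.$$
This is an invariant of the extension, and it is nonzero by Theorem C. By Lemma 3(d) with $x=f$, only the odd part contributes to it.

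Let $\mathcal K_\nu$, for $\nu\in\mathbb Z/16$, be Kitaev's minimal extensions of $\mathrm{sVec}$ [K; DGNO, Appendices A and B]. They are defined over $\mathbb Z[e^{2\pi\sqrt{-1}/16},\frac12]$, hence over $k$. Give them the pairing $\langle\varphi,\psi\rangle=\varphi\psi$.

* For odd $\nu$, $\mathcal K_\nu$ is an Ising category. Its odd simple object has $\gamma=\sqrt2\,\zeta^{-\nu}$.
* For even $\nu$, $\mathcal K_\nu$ is pointed, and both odd simple objects have $q=\zeta^\nu$. Its group of invertible objects is $(\mathbb Z/2)^2$ if $4\mid\nu$, and $\mathbb Z/4$ otherwise.

In all cases, $\Gamma(\mathcal K_\nu)=2\zeta^{-\nu}$.

**Lower bound.** We use the product of extensions from [LKW, BGH]. Given a minimal extension $\mathcal C$, let
$$\mathcal E=(\mathcal B\boxtimes\mathrm{sVec})\oplus(\mathcal C_{\rm odd}\boxtimes\mathcal K_{\nu,\rm odd})\ \subset\ \mathcal C\boxtimes\mathcal K_\nu.$$
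The object $w=f\boxtimes f$ is transparent in $\mathcal E$, and $q(w)=1$. Define $\mathcal C\circ\mathcal K_\nu=\mathcal E_w$. The free module functor identifies $\mathcal B\boxtimes\mathbf 1$ with the even part of $\mathcal E_w$. By (∗), $\mathcal C\circ\mathcal K_\nu$ is a minimal extension.

The free module functor sends $R_{\mathcal E}$ to $2R_{\mathcal E_w}$. For the pairing on $\mathcal E$ pulled back along it, $\gamma(P\boxtimes x)=\gamma(P)\gamma(x)$. Therefore
$$\Gamma(\mathcal C\circ\mathcal K_\nu)=\tfrac12\,\Gamma(\mathcal C)\,\Gamma(\mathcal K_\nu)=\zeta^{-\nu}\,\Gamma(\mathcal C).$$
These sixteen values are distinct. This proves **Theorem A**. ∎

The proof also shows the following.

* The sixteen minimal extensions are the categories $\mathcal C\circ\mathcal K_\nu$, for any one minimal extension $\mathcal C$.
* $\Gamma$ is a complete invariant of minimal extensions.
* There are exactly two Ramond module categories, and each is the odd part of exactly eight minimal extensions.

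## 9. Proof of Theorem B

A *balancing* is a natural automorphism $\theta$ of the identity with $\theta_{X\otimes Y}=s_{X,Y}(\theta_X\otimes\theta_Y)$. It is *ribbon* if $\theta_{X^*}=(\theta_X)^*$.

Let $\theta$ be ribbon on $\mathcal B$, and let $\mathcal C=\mathcal B\oplus\mathcal M$ be a minimal extension.

**Step 1: the obstruction to extending $\theta$ as a balancing.** The maps $s_{X,m}(\theta_X\otimes m)$, for $X\in\mathcal B$ and $m\in\mathcal M$, make $\mathrm{id}_{\mathcal M}$ into a left $\mathcal B$-module autoequivalence. Since $\mathcal M$ is invertible, this autoequivalence is isomorphic to $-\otimes a$ for a unique invertible object $a=a(\mathcal C)$ of $\mathcal B$. Explicitly, there is a natural isomorphism $t_m:m\otimes a\to m$ with
$$t_{X\otimes m}=s_{X,m}(\theta_X\otimes t_m).\tag{8}$$

Naturality of $t$ with respect to $s_{X,m}$, together with (8), gives $s_{X,m\otimes a}=s_{X,m}\otimes a$. Hence $s_{X,a}=\mathrm{id}$ for all $X\in\mathcal B$, and so $a\in\{\mathbf 1,f\}$.

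If $\theta$ extends to a balancing, then $a=\mathbf 1$. Conversely, suppose $a=\mathbf 1$. Put $\theta_m=t_m$, and for $X,Y\in\mathcal C$ put
$$\Delta_{X,Y}=\theta_{X\otimes Y}^{-1}\,s_{X,Y}(\theta_X\otimes\theta_Y).$$
These maps satisfy
$$\Delta_{X\otimes Y,W}(\Delta_{X,Y}\otimes W)=\Delta_{X,Y\otimes W}(X\otimes\Delta_{Y,W}).$$
By (8), $\Delta_{X,Y}=\mathrm{id}$ when $X\in\mathcal B$. Conjugating by the braiding gives the same when $Y\in\mathcal B$.

So $\Delta$ defines an automorphism of the module equivalence $\mathcal M\boxtimes_{\mathcal B}\mathcal M\to\mathcal B$, and is therefore a scalar. Rescaling $t$ makes this scalar 1.

Thus $\theta$ extends to a balancing if and only if $a(\mathcal C)=\mathbf 1$. Two such extensions differ by a character of the grading group. So there are exactly two, and they differ by a sign on $\mathcal M$.

**Step 2: the obstruction to being ribbon.** Suppose $\theta$ has been extended as a balancing. The formula $(\theta'_X)^*=\theta_{X^*}$ defines another extension. So $\theta'=\varepsilon\theta$ on $\mathcal M$, for a sign $\varepsilon=\varepsilon(\mathcal C)$. If $\varepsilon=1$, both extensions are ribbon. If $\varepsilon=-1$, neither is.

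**Step 3: the case $\theta_f=-1$.** Suppose $a=f$. Naturality of $t$ with respect to $t_m$ gives $t_{m\otimes f}=t_m\otimes f$. Naturality with respect to $c_{f,m}$ then gives
$$c_{f,m}\,t_{f\otimes m}=(t_m\otimes f)(c_{f,m}\otimes f)=-(t_m\otimes f)\,c_{f,m\otimes f}=-c_{f,m}(f\otimes t_m).$$
So $t_{f\otimes m}=-f\otimes t_m$. But (8) gives $t_{f\otimes m}=f\otimes t_m$, because $s_{f,m}=\theta_f=-1$. Hence $a=\mathbf 1$.

Extend $\theta$ to a balancing. The dimension of the associated pivotal structure,
$$d(X)=e_X(\theta_X\otimes X^*)\,\mathrm{coev}_X,$$
is a ring homomorphism $\mathrm{Gr}(\mathcal C)\to k$. It has $d(f)=1$. Using the dual from the proof of Lemma 3(b), we find
$$d(X^*)=e_X(\theta'_X\otimes X^*)\,\mathrm{coev}_X=\varepsilon\,d(X)\qquad(X\in\mathcal M).$$

By Theorem C,
$$d(\mathfrak g)=\sum_Ld(L)\,\gamma(P_L)\ne0.$$
The substitution $L\mapsto L\otimes f$ negates the even part of this sum, so that part vanishes. The substitution $L\mapsto L^*$ multiplies the odd part by $\varepsilon$, by unimodularity and Lemma 3(b). Hence $\varepsilon=1$. This proves part 1.

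**Step 4: the case $\theta_f=+1$.** Give $\mathrm{sVec}$ the twist with $\theta_f=1$, and compute the two obstructions for $\mathcal K_\nu$.

For odd $\nu$, let $x$ be the odd simple object. A balancing would satisfy $\theta_{f\otimes x}=-\theta_x$, which is impossible since $f\otimes x\cong x$. So $a(\mathcal K_\nu)=f$.

For even $\nu$, the balancings extending $\theta$ are $q\chi$, where $\chi$ is a character with $\chi(f)=-1$. So $a(\mathcal K_\nu)=\mathbf 1$. For an odd simple object $x$, we get
$$\varepsilon(\mathcal K_\nu)=\chi(x)^{-2}=(-1)^{\nu/2}.$$

Both obstructions are multiplicative under $\circ$. Indeed, the external product $t$ of the isomorphisms (8) for $\mathcal C$ and $\mathcal K_\nu$ satisfies $t_{w\otimes m}=w\otimes t_m$, since $w$ is transparent and $\theta_w=1$. By naturality, $t$ commutes with every action of $\mathbf 1\oplus w$. So it descends to $\mathcal C\circ\mathcal K_\nu$, where it still satisfies (8). Balancings descend in the same way. Thus
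$$a(\mathcal C\circ\mathcal K_\nu)=a(\mathcal C)\otimes f^{\nu},$$
and if $a(\mathcal C)=\mathbf 1$ and $\nu$ is even,
$$\varepsilon(\mathcal C\circ\mathcal K_\nu)=(-1)^{\nu/2}\,\varepsilon(\mathcal C).$$

Replacing $\mathcal C$ by $\mathcal C\circ\mathcal K_1$ if necessary, we may assume $a(\mathcal C)=\mathbf 1$. Replacing it by $\mathcal C\circ\mathcal K_2$ if necessary, we may also assume $\varepsilon(\mathcal C)=1$. Then $\theta$ extends to a ribbon twist on $\mathcal C\circ\mathcal K_\nu$ exactly when $4\mid\nu$. This proves part 2. ∎

## 10. Braided simple extensions

Sebbag [Se] asks when a tensor category $\mathcal B$ with a fiber functor has a *simple extension*. This is a tensor category of the form $\mathcal B\oplus\mathrm{Vec}$, with one new simple object, which is projective. For slightly degenerate $\mathcal B$, pointed or not, the braided version has the following answer: the obvious necessary condition is sufficient.

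**Corollary 8.** *A slightly degenerate $\mathcal B$ has a braided simple extension if and only if $\mathrm{Vec}$ admits the structure of a braided $\mathcal B$-module category. In that case it has exactly eight, and all of them are nondegenerate.*

*Proof.* Let $\mathcal C$ be a braided simple extension, with new simple object $S$. The double braiding makes $\langle S\rangle\simeq\mathrm{Vec}$ a braided module category.

The category $\mathcal C$ is unimodular because $\mathcal B$ is. So $\gamma(S)\ne0$ by Lemmas 2 and 3(a). Since $S\otimes f\cong S$, Lemma 3(d) forces $\mu^f_S=-1$. By (∗), $\mathcal C$ is a minimal extension.

For even $\nu$, the odd part of $\mathcal C\circ\mathcal K_\nu$ is again $\mathrm{Vec}$. For odd $\nu$, it has two simple objects. So exactly eight of the sixteen minimal extensions are simple extensions.

Conversely, suppose $\mathrm{Vec}$ is a braided $\mathcal B$-module category. If it is Ramond, it is the odd part of a minimal extension by §8. Otherwise, the proof of Proposition 4(c) identifies it with the category of modules in $\mathcal B$ over $k$ or $\mathrm{Cl}_1$. Every object of $\mathcal B$ is a summand of its free module, so this forces $\mathcal B=\mathrm{sVec}$. In that case the Ising categories are simple extensions. ∎
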